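\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\dOm}{\partial\Omega}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wti}{\widetilde}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[$W^{2,p}$-Regularity of the Dirichlet Laplacian]
{A Necessary and Sufficient Condition for $W^{2,p}$-Regularity of the
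Dirichlet Laplacian \\ on Lipschitz and NTA Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$ and $1<p<\infty$, we determine the bounded Lipschitz domains
$\Om\subset\bbR^n$, and more generally the bounded non-tangentially accessible domains,
whose Dirichlet Green operator maps $L^p(\Om)$ into $W^{2,p}(\Om)$. The answer is one
inequality, tested on cubes, between harmonic measure and the flatness coefficients of
the boundary. For $p=2$ it decides whether the domain of the Dirichlet Laplacian lies in
$H^2(\Om)$. On simply connected planar Lipschitz domains the same condition governs the
Neumann problem.

The principal tool is a two-sided estimate for the second derivatives of an individual
function vanishing on the boundary. It is obtained by an approximate odd reflection and
requires neither a smallness assumption nor a sign condition on the curvature.
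\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}\label{s1}

A basic question about elliptic boundary value problems is on which domains the solution
gains two full derivatives over the data, up to the boundary. Let $\Om\subset\bbR^n$,
$n\geq2$, be a bounded domain with Dirichlet Green function $G$, and let
\begin{equation}\label{1.1}
(\cG f)(x):=\int_\Om G(x,y)f(y)\,dy,\quad x\in\Om,
\end{equation}
be the solution of $-\Delta u=f$ with zero boundary values. Given $1<p<\infty$, we call
$\Om$ \emph{$p$-regular} if
\begin{equation}\label{1.2}
\cG\big(L^p(\Om)\big)\subseteq W^{2,p}(\Om).
\end{equation}
For $p=2$ this says that the Dirichlet Laplacian satisfies
$\dom(-\Delta_{D,\Om})\subseteq H^2(\Om)$.

Domains of class $C^{1,1}$ are $p$-regular for all $p$ (cf.\ \cite{ADN59},
\cite[Ch.~9]{GT01}). Lipschitz domains need not be \cite{Da79}, and there is a $C^1$
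domain which is not $p$-regular for any $p$ \cite{JK95}. Between these extremes, three
largely separate theories have developed. The first uses the sign of the curvature: convex
domains are $2$-regular by a theorem of Kadlec \cite{Ka64}, and $p$-regular for $1<p\leq2$
\cite{Ad93}, \cite{Fr93}; for domains with an exterior ball condition see \cite{Ad92}. The
second, going back to Kondrat'ev \cite{Ko67}, treats conical points and edges by separation
of variables (cf.\ \cite{Gr85}, \cite{MR10}). The third is perturbative. Maz'ya and
Shaposhnikova \cite[Ch.~14]{MS09} prove $p$-regularity when the gradients of the functions
describing $\dOm$ have small norm as multipliers of $W^{1-1/p,p}(\bbR^{n-1})$, and they
discuss the sharpness of this assumption. Related smallness conditions, stated in terms of
capacity and the second fundamental form, appear in \cite{CM19}. To the best of our
knowledge, no condition has been available which is both necessary and sufficient in the
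class of Lipschitz domains, even for $p=2$. The purpose of this paper is to supply one.

Two obstacles have to be overcome.

$\bullet$ The answer cannot be a smoothness condition on $\dOm$. Convex and re-entrant
corners are equally singular, but only the former are compatible with $2$-regularity. At a
conical point in dimension $n\geq3$, the outcome depends on the lowest Dirichlet eigenvalue
of the spherical cross-section. Some potential-theoretic quantity must therefore enter.

$\bullet$ The usual proofs do not reach a general Lipschitz boundary. Flattening $\dOm$
produces errors in the leading coefficients, which can be absorbed only if they are small.
Integrating $|\nabla^2u|^2$ by parts is confined to $p=2$ and leaves a curvature term which
has no meaning in general.

We work with non-tangentially accessible (NTA) domains, a class which contains all bounded
Lipschitz domains (cf.\ Hypothesis \ref{h2.1}). Put $\delta(x):=\dist(x,\dOm)$. The
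deviation of $\Om$ from a half-space in a ball is measured by
\begin{equation}\label{1.3}
\beta(x,r):=\min_{H}\frac{|(\Om\sd H)\cap B(x,r)|}{|B(x,r)|},\quad x\in\bbR^n,\; r>0,
\end{equation}
where $H$ runs over all open half-spaces and $\sd$ is the symmetric difference. Fix any
number $K\geq10M$, with $M$ the NTA constant of $\Om$, and set
\begin{equation}\label{1.4}
B_x:=B(x,K\delta(x)),\quad \beta(x):=\beta(x,K\delta(x)),\quad x\in\Om.
\end{equation}
Let $\omega$ be the harmonic measure of $\Om$ with a fixed pole $x_0\in\Om$, and introduce
\begin{equation}\label{1.5}
w(x):=\beta(x)\,\frac{\omega(B_x)}{\delta(x)^n},\quad x\in\Om,\qquad
\mu_p(E):=\int_{E\cap\Om}w(x)^p\,dx.
\end{equation}
Our principal result, proved in Section \ref{s6}, reads as follows.

\begin{theorem}\label{t1.1}
Let $\Om\subset\bbR^n$, $n\geq2$, be a bounded NTA domain, let $1<p<\infty$, and put
$p':=p/(p-1)$. Then $\Om$ is $p$-regular if and only if $\mu_p(\Om)<\infty$ and there is a
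constant $C$ such that
\begin{equation}\label{1.6}
\int_\Om\bigg(\frac{\mu_p(Q\cap B_x)}{\omega(B_x)}\bigg)^{p'}dx\leq C\mu_p(Q)
\quad\text{for every cube } Q\subset\bbR^n.
\end{equation}
\end{theorem}

In \eqref{1.5} the factor $\beta$ records the size of a boundary singularity, while
$\omega$ records whether it points inward or outward. Theorem \ref{t1.1} rests on a
statement about individual functions, which holds whether or not $\Om$ is $p$-regular.

\begin{theorem}\label{t1.2}
Let $\Om\subset\bbR^n$, $n\geq2$, be a bounded NTA domain and let $1<p<\infty$. Suppose that
$u\in W^{1,1}_0(\Om)$ and $\Delta u\in L^p(\Om)$. Then $u\in W^{2,p}(\Om)$ if and only if
$\beta\delta^{-2}u\in L^p(\Om)$, and
\begin{equation}\label{1.7}
\|u\|_{W^{2,p}(\Om)}\approx\|\Delta u\|_{L^p(\Om)}+\big\|\beta\delta^{-2}u\big\|_{L^p(\Om)}.
\end{equation}
\end{theorem}

The two halves of Theorem \ref{t1.2} are established in Sections \ref{s3} and \ref{s4}.
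They replace the singular integral $\nabla^2\cG$ by the positive operator
$\beta\delta^{-2}\cG$, which is analyzed in Sections \ref{s5} and \ref{s6}.

Section \ref{s7} contains three consequences. First, the simpler growth condition
\begin{equation}\label{1.8}
\mu_p(B(\xi,r))\leq Cr^n\big(r^{-n}\omega(B(\xi,r))\big)^p,\quad
\xi\in\dOm,\;0<r\leq\operatorname{diam}(\Om),
\end{equation}
is necessary for $p$-regularity and implies $q$-regularity for all $1<q<p$. It thus
identifies the critical exponent of the domain. Second, when $\omega(B(\xi,r))$ is
comparable to $r^{n-1}$, the criterion becomes a purely geometric trace inequality, with no
restriction on the size of its constant. Third, on simply connected planar Lipschitz domains
the criterion also characterizes $W^{2,p}$-regularity for the Neumann problem. We make no
claim about the Neumann problem in higher dimensions.

Several ideas from harmonic analysis are used below. The coefficients \eqref{1.3} are a
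volume version of the $\beta$-numbers of Jones \cite{Jo90}, and the link between such numbers
and Sobolev norms goes back to Dorronsoro \cite{Do85}. They were applied to the Sobolev
regularity of the Beurling transform on domains by Cruz and Tolsa \cite{CT12} and by Tolsa
\cite{To13}. Closest in spirit to Theorem \ref{t1.1} is the work of Prats and Tolsa
\cite{PT15}, where Carleson conditions in the sense of \cite{ARS02} govern the boundedness of
truncated convolution operators on $W^{1,p}(\Om)$. The form of \eqref{1.6} is that of the
testing conditions of Sawyer \cite{Sa82} and Kerman and Sawyer \cite{KS86}. Extension by
reflected Whitney pieces is due to Jones \cite{Jo81}. The additional point in Section
\ref{s4} is to use exact isometries, which commute with $\Delta$, and to show that the glued
function carries no charge on $\dOm$.

We end with some notation. All functions are real-valued. The symbol $B(x,r)$ denotes an
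open ball, $\lambda B$ its concentric dilate, and $|E|$ and $\chi_E$ the Lebesgue measure and
the characteristic function of $E$. Cubes have sides parallel to the axes, and $\omega$ is
viewed as a measure on $\bbR^n$. The space $W^{1,p}_0(\Om)$ is the closure of
$C_0^\infty(\Om)$ in $W^{1,p}(\Om)$, and $H^1_0(\Om):=W^{1,2}_0(\Om)$. We write $\cM$ for the
Hardy--Littlewood maximal operator on $\bbR^n$, functions on $\Om$ being extended by zero.
Unless otherwise stated, the positive constants $c$ and $C$ may depend on $\Om$, $K$, $x_0$,
and the exponents, and $a\approx b$ means $ca\leq b\leq Ca$.

\section{NTA Domains and Flatness Coefficients}\label{s2}

Here we fix the class of domains and collect the geometric facts to be used later. We write
$\Om_-:=\bbR^n\setminus\overline\Om$ and $d_\Om:=\operatorname{diam}(\Om)$. The following
notion is due to Jerison and Kenig \cite{JK82}.

\begin{hypothesis}\label{h2.1}
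The set $\Om\subset\bbR^n$, $n\geq2$, is a bounded domain, and $M\geq2$ is a constant with
the following properties:

$(i)$ For $\xi\in\dOm$ and $0<r\leq d_\Om$, each of the sets $\Om\cap B(\xi,r)$ and
$\Om_-\cap B(\xi,r)$ contains a ball of radius $r/M$ $($a corkscrew ball$)$.

$(ii)$ If $x,y\in\Om$, $k\in\bbN$, and $|x-y|\leq2^k\min\{\delta(x),\delta(y)\}$, then $x$
and $y$ are joined by a chain of at most $Mk$ consecutively intersecting balls $B\subset\Om$,
each having radius between $M^{-1}\dist(B,\dOm)$ and $M\dist(B,\dOm)$.

The number $K$ in \eqref{1.4} satisfies $K\geq10M$.
\end{hypothesis}

Since $\Om$ is bounded, requiring $(i)$ up to the scale $d_\Om$ affects only the value of
$M$. By $(i)$ and the Lebesgue density theorem, $|\dOm|=0$. We denote by $D(\xi,r)$ the ball
of radius $r/(2M)$ concentric with an interior corkscrew ball. Then
\begin{equation}\label{2.1}
r/(2M)\leq\delta(z)\leq r\quad\text{and}\quad B(\xi,4r)\subseteq B_z,\qquad z\in D(\xi,r).
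\end{equation}
The minimum in \eqref{1.3} is attained by compactness; half-spaces which contain or miss the
ball are allowed. The function $\beta(\cdot,\cdot)$ is continuous and bounded by $1$, and
\begin{equation}\label{2.2}
\beta(y,t)\leq(r/t)^n\beta(x,r)\quad\text{whenever } B(y,t)\subseteq B(x,r).
\end{equation}
For a half-space $H$, let $R_H$ denote the orthogonal reflection across $\partial H$.

\begin{lemma}\label{l2.2}
Assume Hypothesis \ref{h2.1}. There are $\eps_0,C>0$, depending only on $n$ and $M$, for
which the following hold.

$(i)$ Let $\xi\in\dOm$, $0<r\leq d_\Om$, and $0\leq\eps\leq\eps_0$. If $H,H'$ are half-spaces
such that both $\Om\sd H$ and $\Om\sd H'$ meet $B(\xi,r)$ in measure at most $\eps r^n$, then
\begin{equation}\label{2.3}
\|DR_H-DR_{H'}\|\leq C\eps,\qquad |R_Hx-R_{H'}x|\leq C\eps(r+|x-\xi|),\quad x\in\bbR^n.
\end{equation}

$(ii)$ Let $y\in\bbR^n$ with $0<\ell:=\delta(y)\leq d_\Om$, and let $H$ be a half-space with
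$|(\Om\sd H)\cap B(y,4\ell)|\leq\eps_0\ell^n$. Then one of the points $y$, $R_Hy$ lies in
$\Om$ and the other in $\Om_-$, and
\begin{equation}\label{2.4}
|R_Hy-y|\leq2.05\,\ell,\qquad 0.95\,\ell\leq\delta(R_Hy)\leq1.05\,\ell.
\end{equation}
\end{lemma}

\begin{proof}
$(i)$ After translating and rescaling, $B(\xi,r)$ is the unit ball $B$. Write
$H=\{x\cdot\nu>a\}$ and $H'=\{x\cdot\nu'>a'\}$ with unit vectors $\nu,\nu'$. If $\eps_0$ is
small, the two corkscrew balls force $H$, $H'$, and their complements to occupy a fixed
fraction of $B$. Hence $|a|,|a'|\leq1-c$. One has
\begin{equation*}
|H\cap B|=m_0(a),\qquad \int_{H\cap B}x\,dx=m_1(a)\nu,
\end{equation*}
where on $[-1+c,1-c]$ the derivative $m_0'$ is bounded away from zero, and $m_1$ is Lipschitz
and bounded below by a positive constant. Both quantities change by at most $2\eps$ when $H$
is replaced by $H'$. Therefore $|a-a'|+|\nu-\nu'|\leq C\eps$, and \eqref{2.3} follows from
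$R_Hx=x-2(x\cdot\nu-a)\nu$.

$(ii)$ Put $\rho:=\ell/40$. For small $\eps_0$, every $\xi\in\dOm\cap B(y,3.5\ell)$ lies
within distance $\rho$ of $\partial H$, since otherwise one of the two corkscrew balls in
$B(\xi,\rho)$ would be contained in $\Om\sd H$. Likewise, every
$z\in\partial H\cap B(y,3.5\ell)$ lies within distance $\rho$ of $\dOm$, since otherwise half
of $B(z,\rho)$ would be contained in $\Om\sd H$.

Consequently, $t:=\dist(y,\partial H)$ satisfies $|t-\ell|\leq\rho$, and
$\delta(R_Hy)\leq t+\rho$. A boundary point nearest to $R_Hy$ thus belongs to $B(y,3.5\ell)$,
which gives $\delta(R_Hy)\geq t-\rho$. This proves \eqref{2.4}. The balls $B(y,\ell/2)$ and
$B(R_Hy,\ell/2)$ meet neither $\dOm$ nor $\partial H$, and are too large to be contained in
$\Om\sd H$. They are therefore disjoint from $\Om\sd H$. Exactly one of them lies in $H$, so
exactly one lies in $\Om$.
\end{proof}

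\begin{lemma}\label{l2.3}
Assume Hypothesis \ref{h2.1} and let $u\in W_0^{1,1}(\Om)$. Then
\begin{equation}\label{2.5}
\lim_{s\downarrow0}\frac1s\int_{\Om\cap\{\delta\leq2s\}}|u|\,dx=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\{\xi_i\}$ be a maximal $s$-separated subset of $\dOm$. The balls $B(\xi_i,3s)$ cover
$\{\delta\leq2s\}$ with bounded overlap. The zero extension of $u$ belongs to
$W^{1,1}(\bbR^n)$ and vanishes on a fixed fraction of each of these balls. Poincar\'e's
inequality therefore bounds the integral in \eqref{2.5} by
$Cs\int_{\Om\cap\{\delta<3s\}}|\nabla u|\,dx=o(s)$.
\end{proof}

\section{A Hardy--Rellich-Type Inequality on NTA Domains}\label{s3}

This section proves the lower bound for $\|u\|_{W^{2,p}(\Om)}$ in \eqref{1.7}. The underlying
observation is that a function which vanishes on $\dOm$ can be close to a nonzero affine
function only where $\Om$ is close to a half-space.

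\begin{lemma}\label{l3.1}
Let $\Om\subset\bbR^n$ be open. Suppose that $U$ and $\chi_\Om U$ belong to
$W^{1,1}_{\rm loc}(\bbR^n)$, with $\nabla(\chi_\Om U)=\chi_\Om\nabla U$. Then for every
affine function $P$, every $x\in\bbR^n$, and every $r>0$,
\begin{equation}\label{3.1}
\beta(x,r)|P(x)|\leq\frac{C}{r^n}\int_{B(x,5r)}\big(|U-P|+r|\nabla(U-P)|\big)\,dy,
\end{equation}
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
We may take $x=0$, $r=1$, and $P(y)=\gamma y_n-a$ with $\gamma\geq0$ and $a\neq0$. Put
$\chi:=\chi_\Om$ and $e:=U-P$, and let $\cE$ be the integral in \eqref{3.1}. Let $B'$ be the
unit ball of $\bbR^{n-1}$, and let $S$ be one of the sets
\begin{equation*}
B(0,1),\qquad S_+:=B'\times(3,4),\qquad S_-:=B'\times(-4,-3).
\end{equation*}
We first claim that if $|P|\geq\lambda\geq\gamma$ on $S$ for some $\lambda>0$, then
\begin{equation}\label{3.2}
\int_S|\chi-c_S|\,dy\leq C\cE/\lambda\quad\text{for some } c_S\in\{0,1\}.
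\end{equation}
Indeed, $v:=\chi U/P=\chi+\chi e/P$ belongs to $W^{1,1}(S)$, and
$\nabla v=\chi\nabla(e/P)$. Hence $|v-\chi|\leq|e|/\lambda$ and
$|\nabla v|\leq(|e|+|\nabla e|)/\lambda$. If $\bar v$ is the mean of $v$ over $S$,
Poincar\'e's inequality yields $\int_S|\chi-\bar v|\,dy\leq C\cE/\lambda$. Taking for $c_S$
an element of $\{0,1\}$ nearest to $\bar v$, one has $|\chi-c_S|\leq2|\chi-\bar v|$, and
\eqref{3.2} follows.

If $|a|\geq2\gamma$, we apply \eqref{3.2} to $S=B(0,1)$ with $\lambda=|a|/2$. A half-space
which contains or misses $B(0,1)$ then shows that $\beta(0,1)|a|\leq C\cE$.

If $|a|<2\gamma$, we normalize $\gamma=1$. Then \eqref{3.2} holds on $S_\pm$ with $\lambda=1$
and certain constants $c_\pm\in\{0,1\}$. For a.e.\ $y'\in B'$, the functions $e(y',\cdot)$
and $(\chi U)(y',\cdot)$ have absolutely continuous representatives on $(-4,4)$, and
\begin{equation*}
m(y'):=\sup_{|t|<4}|e(y',t)|\quad\text{satisfies}\quad\int_{B'}m(y')\,dy'\leq C\cE.
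\end{equation*}
Suppose $m(y')<1$. Then $U(y',\cdot)>0$ on the interval $(a+m(y'),4)$, which contains
$(3,4)$. On this interval $\chi=(\chi U)/U$ agrees a.e.\ with a continuous function, so it is
a.e.\ constant. It follows that
\begin{equation}\label{3.3}
\int_a^4|\chi(y',t)-c_+|\,dt\leq6m(y')+6\int_3^4|\chi(y',t)-c_+|\,dt.
\end{equation}
When $m(y')\geq1$, \eqref{3.3} is trivial. The same reasoning applies on $(-4,a)$ with $c_-$.
Integrating in $y'$, we find that $\chi$ is within $C\cE$, in $L^1(B(0,1))$, of
$c_+\chi_{\{y_n>a\}}+c_-\chi_{\{y_n<a\}}$. On $B(0,1)$ the latter function agrees a.e.\ with
the characteristic function of a half-space. Thus $\beta(0,1)\leq C\cE$, and $|P(0)|<2$.
\end{proof}

\begin{theorem}\label{t3.2}
Assume Hypothesis \ref{h2.1} and let $1<p<\infty$. Then
\begin{equation}\label{3.4}
\big\|\beta\delta^{-2}u\big\|_{L^p(\Om)}\leq C\|u\|_{W^{2,p}(\Om)},\quad
u\in W^{2,p}(\Om)\cap W_0^{1,1}(\Om).
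\end{equation}
\end{theorem}

\begin{proof}
NTA domains are uniform. By Jones's extension theorem \cite[Theorem~1]{Jo81}, $u$ is
therefore the restriction of some $U\in W^{2,p}(\bbR^n)$ with
$\|U\|_{W^{2,p}(\bbR^n)}\leq C\|u\|_{W^{2,p}(\Om)}$. Since $\chi_\Om U$ is the zero extension
of $u\in W^{1,1}_0(\Om)$, Lemma \ref{l3.1} applies to $U$.

Recall that at a Lebesgue point $x$ of a function $V\in W^{1,1}_{\rm loc}(\bbR^n)$,
\begin{equation}\label{3.5}
\frac1{\rho^n}\int_{B(x,\rho)}|V-V(x)|\,dy\leq
C\int_0^\rho\frac1{t^n}\int_{B(x,t)}|\nabla V|\,dy\,dt,\quad\rho>0.
\end{equation}
Let $x\in\Om$ be a Lebesgue point of $U$ and $\nabla U$, and put
$P(y):=U(x)+\nabla U(x)\cdot(y-x)$. Applying \eqref{3.5} first to $\nabla U$ and then to
$U-P$, we bound the right-hand side of \eqref{3.1} by $Cr^2\cM(|\nabla^2U|)(x)$. The choice
$r=K\delta(x)$ gives
\begin{equation}\label{3.6}
\beta(x)\delta(x)^{-2}|u(x)|\leq C\cM\big(|\nabla^2U|\big)(x)\quad\text{for a.e. } x\in\Om,
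\end{equation}
and \eqref{3.4} follows from the boundedness of $\cM$ on $L^p(\bbR^n)$.
\end{proof}

\section{Odd Reflection Across a Non-Smooth Boundary}\label{s4}

We turn to the other half of Theorem \ref{t1.2}. In a half-space it is proved by odd
reflection. In a general domain we reflect each exterior Whitney ball across its own
best-fitting hyperplane and glue the results. Every error created by the gluing carries a
factor $\beta$. It can therefore be handled by interior estimates alone, and nothing has to
be absorbed.

\begin{theorem}\label{t4.1}
Assume Hypothesis \ref{h2.1} and let $1<p<\infty$. Suppose that $u\in W^{1,1}_0(\Om)$,
$\Delta u\in L^p(\Om)$, and
\begin{equation}\label{4.1}
F:=|\Delta u|+\beta\delta^{-2}|u|\in L^p(\Om).
\end{equation}
Then $u$ has an extension $\wti u\in L^1(\bbR^n)$, supported within distance $d_\Om$ of
$\Om$, whose distributional Laplacian satisfies
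\begin{equation}\label{4.2}
\|\Delta\wti u\|_{L^p(\bbR^n)}\leq C\|F\|_{L^p(\Om)}.
\end{equation}
In particular, $u\in W^{2,p}(\Om)$ and $\|u\|_{W^{2,p}(\Om)}\leq C\|F\|_{L^p(\Om)}$.
\end{theorem}

\begin{proof}
By interior regularity, $u\in W^{2,p}_{\rm loc}(\Om)$. We proceed in four steps.

\smallskip
\noindent Step I: \emph{Construction of $\wti u$.}
Choose a Whitney covering of $\Om_-$ (cf.\ \cite[Ch.~VI]{St70}) by balls
\begin{equation*}
W_j:=B(y_j,\ell_j/100),\quad y_j\in\Om_-,\quad \ell_j:=\delta(y_j),
\end{equation*}
of bounded overlap, together with functions $\theta_j\in C_0^\infty(W_j)$ such that
$\sum_j\theta_j=1$ on $\Om_-$ and $|\nabla^k\theta_j|\leq C\ell_j^{-k}$, $k=0,1,2$. Let $H_j$
be a half-space realizing $\beta(y_j,4\ell_j)$, and put $R_j:=R_{H_j}$. Call the index $j$
\emph{admissible} if
\begin{equation}\label{4.3}
\ell_j\leq d_\Om\quad\text{and}\quad|(\Om\sd H_j)\cap B(y_j,4\ell_j)|\leq\eps_0\ell_j^n.
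\end{equation}
For admissible $j$, Lemma \ref{l2.2}\,$(ii)$ shows that $x_j:=R_jy_j\in\Om$ and
\begin{equation}\label{4.4}
|x_j-y_j|\leq2.05\,\ell_j,\qquad0.95\,\ell_j\leq\delta(x_j)\leq1.05\,\ell_j.
\end{equation}
Since $\delta\leq d_\Om/2$ in $\Om$, this forces $\ell_j\leq0.6\,d_\Om$. By \eqref{4.4} and
the bounded overlap of the $W_j$, the balls $V_j:=B(x_j,\ell_j/2)$, with $j$ admissible, lie
in $\Om$ and have bounded overlap. Moreover, $\delta\approx\ell_j$ on $V_j$, and
$R_jW_j\subset\frac12V_j$. We define
\begin{equation}\label{4.5}
\wti u:=u\ \text{ in }\Om,\qquad
\wti u:=-\sum_{j\text{ admissible}}\theta_j\,(u\circ R_j)\ \text{ in }\Om_-.
\end{equation}
Then $\wti u\in L^1(\bbR^n)\cap W^{2,p}_{\rm loc}(\bbR^n\setminus\dOm)$, the support of
$\wti u$ is as stated, and
\begin{equation}\label{4.6}
\int_{\{\delta\leq s\}}|\wti u|\,dx\leq C\int_{\Om\cap\{\delta\leq2s\}}|u|\,dx,\quad s>0.
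\end{equation}
Let $h$ denote the Laplacian of $\wti u$ computed in $\bbR^n\setminus\dOm$.

\smallskip
\noindent Step II: \emph{The estimate $\|h\|_{L^p(\bbR^n)}\leq C\|F\|_{L^p(\Om)}$.}
In $\Om$ one has $|h|\leq F$. In $\Om_-$ the function $h$ vanishes outside the admissible
balls $W_j$. Fix an admissible $j$, and put
\begin{equation*}
I_j:=\{i\,|\,W_i\cap W_j\neq\emptyset\},\qquad b_j:=\beta(y_j,5\ell_j).
\end{equation*}
The set $I_j$ has at most $C$ elements. For $i\in I_j$ one has
$99/101\leq\ell_i/\ell_j\leq101/99$ and $B(y_i,4\ell_i)\subset B(y_j,5\ell_j)$. The minimality
of $H_i$ thus gives
\begin{equation}\label{4.7}
|(\Om\sd H_i)\cap B(y_i,4\ell_i)|\leq Cb_j\ell_j^n,\quad i\in I_j.
\end{equation}

Let $i\in I_j$ be admissible and let $x\in V_i$. By \eqref{4.4}, $|x-y_j|\leq3\ell_j$ and
$\delta(x)\geq0.4\,\ell_j$. As $K\geq20$, it follows that $B(y_j,5\ell_j)\subseteq B_x$, and
\eqref{2.2} yields $b_j\leq C\beta(x)$. On the other hand, the interior
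Calder\'on--Zygmund estimate \cite[Theorem~9.11]{GT01}, after rescaling, states that
\begin{equation*}
N_i:=\sum_{k=0}^2\ell_i^{k-2}\big\|\nabla^ku\big\|_{L^p(\frac12V_i)}
\leq C\big(\|\Delta u\|_{L^p(V_i)}+\ell_i^{-2}\|u\|_{L^p(V_i)}\big).
\end{equation*}
Since also $b_j\leq1$, we conclude that
\begin{equation}\label{4.8}
b_jN_i\leq C\|F\|_{L^p(V_i)}\quad\text{for all admissible } i\in I_j.
\end{equation}
We claim that
\begin{equation}\label{4.9}
\|h\|_{L^p(W_j)}\leq C\sum_{i\in I_j\text{ admissible}}\|F\|_{L^p(V_i)}.
\end{equation}
Let $\eps_1>0$ be a small constant depending on $n$ and $M$. If $b_j\geq\eps_1$, Leibniz's
rule bounds the left-hand side of \eqref{4.9} by $C\sum_iN_i$, and the claim follows from
\eqref{4.8}.

Suppose that $b_j<\eps_1$. By \eqref{4.7}, every $i\in I_j$ is then admissible. Let
$\xi\in\dOm$ be nearest to $y_j$. Since $B(\xi,\ell_j)\subset B(y_i,4\ell_i)$ for all
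$i\in I_j$, Lemma \ref{l2.2}\,$(i)$ and \eqref{4.7} give
\begin{equation}\label{4.10}
\|DR_i-DR_j\|\leq Cb_j,\qquad|R_iy-R_jy|\leq Cb_j\ell_j,\quad y\in W_j.
\end{equation}
For small $\eps_1$, the affine maps $(1-t)R_j+tR_i$, $0\leq t\leq1$, therefore send $W_j$
into $\frac12V_j$ and have Jacobians of modulus at least $1/2$. Applying the fundamental
theorem of calculus in $t$ to $u$ and $\nabla u$ composed with these maps, one finds that
$v_i:=u\circ R_i-u\circ R_j$ satisfies
\begin{equation}\label{4.11}
\ell_j^{-2}\|v_i\|_{L^p(W_j)}+\ell_j^{-1}\|\nabla v_i\|_{L^p(W_j)}\leq Cb_jN_j.
\end{equation}
Now $\sum_{i\in I_j}\theta_i=1$ on $W_j$, and $\Delta$ commutes with reflections. Hence
\begin{equation}\label{4.12}
-h=\sum_{i\in I_j}\big[\theta_i\,(\Delta u)\circ R_i+2\nabla\theta_i\cdot\nabla v_i
+v_i\Delta\theta_i\big]\quad\text{on } W_j.
\end{equation}
Together with \eqref{4.8} and \eqref{4.11}, this proves \eqref{4.9}. Summing the $p$th powers
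of \eqref{4.9} over $j$ completes Step II.

\smallskip
\noindent Step III: \emph{Cut-off functions which are almost even.}
Fix a radial $\zeta\in C_0^\infty(B(0,1))$ with $\zeta\geq0$, $\int\zeta\,dx=1$, and
$\zeta>0$ on $\overline{B(0,3/4)}$. For $0<s\leq d_\Om$ put $\zeta_s:=s^{-n}\zeta(\cdot/s)$.
By Hypothesis \ref{h2.1}\,$(i)$ there is $c_0\in(0,1/2)$ such that
$c_0\leq\chi_\Om*\zeta_s\leq1-c_0$ wherever $\delta\leq s/4$. Choose $\Phi\in C^\infty(\bbR)$
with $\Phi(1-t)=\Phi(t)$, $\Phi(0)=1$, and $\Phi=0$ on $[c_0,1-c_0]$, and set
\begin{equation}\label{4.13}
\eta_s:=\Phi(\chi_\Om*\zeta_s).
\end{equation}
Then $\eta_s=0$ where $\delta\leq s/4$, $\eta_s=1$ where $\delta\geq s$, and
$|\nabla^k\eta_s|\leq Cs^{-k}$ for $0\leq k\leq3$.

Fix $\phi\in C_0^\infty(\bbR^n)$; in this step constants may depend on $\phi$. Put
$\psi_s:=\phi\,\Delta\eta_s$. The changes of variables $y=R_jx$ in \eqref{4.5} give
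\begin{equation}\label{4.14}
\int_{\bbR^n}\wti u\,\psi_s\,dx=\int_\Om u\,\Xi_s\,dx,\qquad
\Xi_s(x):=\psi_s(x)-\sum_{j\text{ admissible}}(\theta_j\psi_s)(R_jx).
\end{equation}
We claim that
\begin{equation}\label{4.15}
|\Xi_s(x)|\leq C\big(\beta(x)s^{-2}+s^{-1}\big)\chi_{\{s/5\leq\delta\leq2s\}}(x),\quad x\in\Om.
\end{equation}
If the $j$th term in \eqref{4.14} is nonzero, then $|x-x_j|<\ell_j/100$ and $W_j$ meets
$\{s/4\leq\delta\leq s\}$. By \eqref{4.4}, there are at most $C$ such terms, and $\Xi_s(x)=0$
unless $s/5\leq\delta(x)\leq2s$. In particular $|\Xi_s|\leq Cs^{-2}$. It therefore suffices
to prove \eqref{4.15} when $\ell:=\delta(x)\in[s/5,2s]$ and $\beta(x)$ is smaller than a
constant of our choosing.

Let $H$ realize $\beta(x)$ and put $R:=R_H$. By Lemma \ref{l2.2}\,$(ii)$, $Rx\in\Om_-$.
Consider
\begin{equation*}
J:=\{j\,|\,|y_j-x|\leq3\ell,\ 0.9\,\ell\leq\ell_j\leq1.1\,\ell\}.
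\end{equation*}
This set has at most $C$ elements. By \eqref{2.4} and \eqref{4.4}, it contains every $j$ with
$\theta_j(Rx)\neq0$ and every admissible $j$ with $\theta_j(R_jx)\neq0$. For $j\in J$ one has
$\ell_j\leq d_\Om$ and $B(y_j,4\ell_j)\subset B_x$, so that
\begin{equation*}
|(\Om\sd H_j)\cap B(y_j,4\ell_j)|\leq|(\Om\sd H)\cap B(y_j,4\ell_j)|\leq C\beta(x)\ell_j^n.
\end{equation*}
Hence every $j\in J$ is admissible. Lemma \ref{l2.2}\,$(i)$, applied with $r=\ell_j$ at a
boundary point nearest to $y_j$, gives $|R_jx-Rx|\leq C\beta(x)s$. The functions
$\theta_j\psi_s$, $j\in J$, have Lipschitz constants at most $Cs^{-3}$, and
$\sum_{j\in J}\theta_j(Rx)=1$. Consequently,
\begin{equation}\label{4.16}
|\Xi_s(x)|\leq|\psi_s(x)-\psi_s(Rx)|+C\beta(x)s^{-2}.
\end{equation}

To estimate the first term, let $\eta_s^H:=\Phi(\chi_H*\zeta_s)$. Since $\zeta$ is radial,
$(\chi_H*\zeta_s)\circ R=1-\chi_H*\zeta_s$. The symmetry of $\Phi$ then shows that
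$\eta_s^H$, and with it $\Delta\eta_s^H$, is invariant under $R$. Both $B(x,s)$ and $B(Rx,s)$
are contained in $B(x,8\ell)\subset B_x$. Thus, at the two points $x$ and $Rx$,
\begin{equation*}
\big|\nabla^k\big((\chi_\Om-\chi_H)*\zeta_s\big)\big|\leq C\beta(x)s^{-k},\quad k=0,1,2,
\end{equation*}
and hence $|\Delta\eta_s-\Delta\eta_s^H|\leq C\beta(x)s^{-2}$ there. Finally,
$|\phi(x)-\phi(Rx)|\leq Cs$. Inserting these estimates into \eqref{4.16} proves \eqref{4.15}.

Since $\beta\delta^{-2}u\in L^1(\Om)$, it follows from \eqref{4.14}, \eqref{4.15}, and Lemma
\ref{l2.3} that
\begin{equation}\label{4.17}
\bigg|\int_{\bbR^n}\wti u\,\phi\,\Delta\eta_s\,dx\bigg|\leq
C\int_{\Om\cap\{\delta\leq2s\}}\big(\beta\delta^{-2}+s^{-1}\big)|u|\,dx\to0
\quad\text{as } s\downarrow0.
\end{equation}

\smallskip
\noindent Step IV: \emph{The distribution $\Delta\wti u$ has no part supported on $\dOm$.}
As $\phi\eta_s\in C_0^\infty(\bbR^n\setminus\dOm)$,
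\begin{equation}\label{4.18}
\int_{\bbR^n}h\,\phi\,\eta_s\,dx=\int_{\bbR^n}\wti u\,
\big(\eta_s\Delta\phi+2\nabla\phi\cdot\nabla\eta_s+\phi\,\Delta\eta_s\big)\,dx.
\end{equation}
Let $s\downarrow0$. Then $\eta_s\to1$ boundedly and almost everywhere. The second term on the
right tends to zero by \eqref{4.6} and Lemma \ref{l2.3}, and the third by \eqref{4.17}.
Therefore $\Delta\wti u=h$ in $\bbR^n$, and \eqref{4.2} follows from Step II.

Being compactly supported, $\wti u$ is the convolution of $h$ with the fundamental solution
of $\Delta$. The last assertion of the theorem now follows from the Calder\'on--Zygmund
inequality \cite[Theorem~9.9]{GT01} and, for the lower-order derivatives, Young's inequality.
\end{proof}

Theorems \ref{t3.2} and \ref{t4.1} together prove Theorem \ref{t1.2}.

\section{Green Potentials on NTA Domains}\label{s5}

In this section $\cG$ is compared with an integral over non-tangential regions. The following
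properties of NTA domains are due to Jerison and Kenig \cite[Sect.~4]{JK82}; see also
\cite{Ai01} and \cite{AH08}, which include the case $n=2$.

\begin{theorem}\label{t5.1}
Assume Hypothesis \ref{h2.1}. There are $M_1>1$ and $r_1>0$, with $2M_1r_1<\delta(x_0)$, such
that the following hold for all $\xi\in\dOm$.

$(i)$ For every $r>0$, one has $0<\omega(B(\xi,2r))\leq C\omega(B(\xi,r))$.

$(ii)$ If $x\in\Om$ and $\delta(x)\leq r_1$, then
$G(x,x_0)\approx\delta(x)^{2-n}\omega(B(x,2\delta(x)))$.

$(iii)$ If $0<r\leq r_1$, and $v_1,v_2$ are positive harmonic functions in
$\Om\cap B(\xi,M_1r)$ which vanish continuously on $\dOm\cap B(\xi,M_1r)$, then
$v_1(x)/v_2(x)\approx v_1(x')/v_2(x')$ for all $x,x'\in\Om\cap B(\xi,r)$.
\end{theorem}

We use $(i)$ in the following form, to which we refer as \emph{doubling}. Suppose that two
balls have comparable radii, that the distance between their centers is at most a fixed
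multiple of these radii, and that the closed concentric half of each ball meets $\dOm$. Then
the two balls have comparable harmonic measure.

Two elementary bounds are also needed. First,
\begin{equation}\label{5.1}
G(x,y)\leq C\delta(x)^{2-n}\max\{1,\delta(x)/|x-y|\}^{n-1},\quad x,y\in\Om.
\end{equation}
For $n\geq3$ this follows from $G(x,y)\leq C|x-y|^{2-n}$. For $n=2$, comparison with the Green
function of the complement of an exterior corkscrew disk at scale $\delta(x)$ near $x$ gives
$G(x,y)\leq C+C\log^+(\delta(x)/|x-y|)$. Second, for each $\Lambda>0$,
\begin{equation}\label{5.2}
G(x,y)\geq c_\Lambda\delta(x)^{2-n}\quad\text{if } |x-y|\leq\Lambda\min\{\delta(x),\delta(y)\}.
\end{equation}
Indeed, $G(\cdot,y)\geq c\,\delta(y)^{2-n}$ on $B(y,\delta(y)/2)$, and the mean value
inequality for superharmonic functions carries this bound along the chains of Hypothesis
\ref{h2.1}\,$(ii)$. We abbreviate
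\begin{equation}\label{5.3}
g(x):=\delta(x)^{2-n}\omega(B_x),\quad\text{so that}\quad w=\beta\delta^{-2}g.
\end{equation}
The next lemma is a part of the known sharp Green function estimates (cf.\ \cite{Bo00} for
Lipschitz domains). We include its short proof.

\begin{lemma}\label{l5.2}
Assume Hypothesis \ref{h2.1} and let $x,y\in\Om$. Then
\begin{align}
G(x,y)&\leq\frac{Cg(x)}{\omega(B(x,4|x-y|))}&&\text{if } |x-y|\geq\delta(x)/2,\label{5.4}\\
G(x,y)&\geq\frac{c\,g(x)}{\omega(B_y)}&&\text{if } x\in B_y.\label{5.5}
\end{align}
\end{lemma}

\begin{proof}
Put $\rho:=|x-y|$, $\tau:=\min\{1/(4M_1),r_1/d_\Om\}$, and $r:=\tau\rho$. If
$\delta(x)\geq r$, then \eqref{5.4} follows from \eqref{5.1} and doubling. If in addition
$x\in B_y$, then $\rho\leq C\min\{\delta(x),\delta(y)\}$, and \eqref{5.5} follows from
\eqref{5.2} and doubling.

Suppose that $\delta(x)<r$. Let $\xi\in\dOm$ be nearest to $x$, and let $A$ be the center of
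$D(\xi,r)$. Neither $y$ nor $x_0$ lies in $B(\xi,M_1r)$. Hence Theorem \ref{t5.1} gives
\begin{equation}\label{5.6}
G(x,y)\approx G(x,x_0)\frac{G(A,y)}{G(A,x_0)}\approx
g(x)\,\frac{r^{n-2}G(A,y)}{\omega(B(\xi,r))}.
\end{equation}
Since $|A-y|\geq\rho/2\geq\delta(A)$, \eqref{5.1} shows that $r^{n-2}G(A,y)\leq C$, and
\eqref{5.4} follows by doubling. If $x\in B_y$, then $\rho/K\leq\delta(y)\leq2\rho$. In this
case $r^{n-2}G(A,y)\geq c$ by \eqref{5.2}, and $\omega(B_y)\approx\omega(B(\xi,r))$. This
proves \eqref{5.5}.
\end{proof}

For measurable $f\geq0$ we now define
\begin{equation}\label{5.7}
(Tf)(x):=\int_{\{z\in\Om\,|\,x\in B_z\}}\frac{f(z)}{\omega(B_z)}\,dz,\quad x\in\Om.
\end{equation}

\begin{lemma}\label{l5.3}
Assume Hypothesis \ref{h2.1}. If $f\geq0$ is supported in $B(x_0,2d_\Om)$, then
\begin{equation}\label{5.8}
\int_{|x-y|\geq\delta(x)/2}\frac{f(y)\,dy}{\omega(B(x,4|x-y|))}\leq C(T\cM f)(x),\quad x\in\Om.
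\end{equation}
Moreover, for every $f\geq0$ on $\Om$,
\begin{equation}\label{5.9}
c\,w\,Tf\leq\beta\delta^{-2}\cG f\leq C\big(w\,T\cM f+\cM f\big)\quad\text{in }\Om.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi\in\dOm$ be nearest to $x$, and put $\rho_k:=2^{k-1}\delta(x)$, $k\geq0$. We split
the integral in \eqref{5.8} into the shells $\rho_k\leq|x-y|<2\rho_k$. Only those with
$\rho_k\leq3d_\Om$ contribute. For such $k$ let $D_k:=D(\xi,\min\{\rho_k,d_\Om\})$, so that
$|D_k|\approx\rho_k^n$. By \eqref{2.1} and doubling, every $z\in D_k$ satisfies
\begin{equation*}
x\in B_z,\qquad\omega(B_z)\approx\omega(B(x,4\rho_k)),\qquad
\int_{B(x,2\rho_k)}f\,dy\leq C\rho_k^n(\cM f)(z).
\end{equation*}
The $k$th shell thus contributes at most $C\int_{D_k}\omega(B_z)^{-1}(\cM f)(z)\,dz$. Since
$\delta\approx\rho_k$ on $D_k$, these balls have bounded overlap, and \eqref{5.8} follows.

The first inequality in \eqref{5.9} is immediate from \eqref{5.5} and \eqref{5.3}. For the
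second, \eqref{5.1} shows that $B(x,\delta(x)/2)$ contributes at most
$C\delta(x)^2(\cM f)(x)$ to $(\cG f)(x)$. By \eqref{5.4} and \eqref{5.8}, the rest of $\Om$
contributes at most $Cg(x)(T\cM f)(x)$.
\end{proof}

\section{The Class of $p$-Regular Domains}\label{s6}

We can now prove Theorem \ref{t1.1}, in a slightly expanded form.

\begin{theorem}\label{t6.1}
Assume Hypothesis \ref{h2.1} and let $1<p<\infty$. Then the following are equivalent:

$(i)$ $\Om$ is $p$-regular.

$(ii)$ $\|\beta\delta^{-2}\cG f\|_{L^p(\Om)}\leq C\|f\|_{L^p(\Om)}$ for all $f\geq0$.

$(iii)$ $\|w\,Tf\|_{L^p(\Om)}\leq C\|f\|_{L^p(\Om)}$ for all $f\geq0$.

$(iv)$ $\mu_p(\Om)<\infty$, and \eqref{1.6} holds.
\end{theorem}

\begin{proof}
$(i)\Leftrightarrow(ii)$. The operator $\cG$ is bounded on $L^p(\Om)$. By the closed graph
theorem and the density of $L^\infty(\Om)$ in $L^p(\Om)$, $(i)$ is therefore equivalent to
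the estimate $\|\cG f\|_{W^{2,p}(\Om)}\leq C\|f\|_{L^p(\Om)}$ for bounded $f$. For such $f$
one has $\cG f\in H^1_0(\Om)\subset W^{1,1}_0(\Om)$. By Theorem \ref{t1.2}, this estimate
holds if and only if the one in $(ii)$ holds for all bounded $f$. The latter is equivalent to
$(ii)$, by monotone convergence and the inequality $|\cG f|\leq\cG|f|$.

$(ii)\Leftrightarrow(iii)$. This follows from \eqref{5.9} and the boundedness of $\cM$ on
$L^p(\bbR^n)$.

$(iii)\Rightarrow(iv)$. Write $\mu:=\mu_p$, so that $\|w\,Tf\|_{L^p(\Om)}=\|Tf\|_{L^p(\mu)}$.
By \eqref{2.1} with $r=d_\Om$, one has $T1\geq c$ on $\Om$. Hence $\mu(\Om)<\infty$. By
Fubini's theorem and duality, $(iii)$ is equivalent to
\begin{equation}\label{6.1}
\int_\Om\bigg(\frac1{\omega(B_x)}\int_{B_x}\varphi\,d\mu\bigg)^{p'}dx\leq
C\int_\Om\varphi^{p'}d\mu,\quad\varphi\geq0.
\end{equation}
The choice $\varphi=\chi_Q$ gives \eqref{1.6}.

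$(iv)\Rightarrow(iii)$. We verify \eqref{6.1}. There are finitely many dyadic grids in
$\bbR^n$ such that every ball of radius $r$ lies in a cube from one of them of side length at
most $12r$ (cf.\ \cite{LN19}). For a cube $Q$ of side length $\ell(Q)$, put
\begin{equation*}
E_Q:=\{x\in\Om\,|\,B_x\subseteq Q,\ \ell(Q)\leq12K\delta(x)\},\qquad
a_Q:=\mu(Q)^{p'}\int_{E_Q}\omega(B_x)^{-p'}dx.
\end{equation*}
The left-hand side of \eqref{6.1} is then at most the sum, over these grids $\mathcal D$, of
\begin{equation}\label{6.2}
\sum_{Q\in\mathcal D,\ \mu(Q)>0}a_Q\bigg(\frac1{\mu(Q)}\int_Q\varphi\,d\mu\bigg)^{p'}.
\end{equation}
The dyadic Carleson embedding theorem, which is valid for arbitrary finite measures (cf.\
\cite{Sa82}), bounds \eqref{6.2} by $C\int\varphi^{p'}d\mu$ provided that
\begin{equation}\label{6.3}
\sum_{Q\in\mathcal D,\ Q\subseteq Q_0}a_Q\leq C\mu(Q_0),\quad Q_0\in\mathcal D.
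\end{equation}

To prove \eqref{6.3}, let $Q\subseteq Q_0$ with $E_Q\neq\emptyset$. Then $Q$ contains a point
$\xi\in\dOm$, and $\ell(Q)\leq12Kd_\Om$. Put $D_Q:=D(\xi,\min\{\sqrt n\,\ell(Q),d_\Om\})$, so
that $|D_Q|\approx|Q|$. By \eqref{2.1} and doubling,
\begin{equation*}
Q\cap\Om\subseteq B_z\quad\text{and}\quad\omega(B_z)\approx\omega(B_x),\qquad
z\in D_Q,\ x\in E_Q.
\end{equation*}
Consequently,
\begin{equation}\label{6.4}
a_Q\leq C\int_{D_Q}\bigg(\frac{\mu(Q_0\cap B_z)}{\omega(B_z)}\bigg)^{p'}dz.
\end{equation}
If $z\in D_Q$, then $\ell(Q)\approx\delta(z)$ and $\dist(z,Q)\leq C\ell(Q)$. Thus the balls
$D_Q$, $Q\in\mathcal D$, have bounded overlap. Summing \eqref{6.4} and applying \eqref{1.6}
to $Q_0$ yields \eqref{6.3}.
\end{proof}

\begin{remark}\label{r6.2}
Since $(i)$ involves neither $K$ nor $x_0$, the validity of $(iv)$ is independent of these
choices. The condition $\mu_p(\Om)<\infty$ by itself holds if and only if $G(\cdot,x_0)$ is
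of class $W^{2,p}$ in $\Om$ outside a neighborhood of $x_0$. To see this, apply Theorems
\ref{t1.2} and \ref{t5.1}\,$(ii)$ to $\cG f$, where $f\in C_0^\infty(B(x_0,\delta(x_0)/2))$ is
radial about $x_0$ and has integral one.
\end{remark}

\section{Critical Exponents, Trace Inequalities, and the Neumann Problem}\label{s7}

This final section is devoted to consequences of Theorem \ref{t6.1}. We begin with the growth
condition \eqref{1.8}. The argument for its sufficiency is of Fefferman--Phong type (cf.\
\cite{Fe83}).

\begin{corollary}\label{c7.1}
Assume Hypothesis \ref{h2.1} and let $1<p<\infty$. If $\Om$ is $p$-regular, then \eqref{1.8}
holds. If \eqref{1.8} holds, then $\Om$ is $q$-regular for every $q\in(1,p)$. In particular,
the exponents for which $\Om$ is regular form a possibly empty interval, and its right
endpoint is the supremum of the exponents satisfying \eqref{1.8}.
\end{corollary}

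\begin{proof}
Let $f:=\chi_{D(\xi,r)}$. By \eqref{2.1} and doubling, $Tf\geq cr^n/\omega(B(\xi,r))$ on
$\Om\cap B(\xi,r)$. Thus Theorem \ref{t6.1}\,$(iii)$ implies \eqref{1.8}.

Conversely, \eqref{1.8} and doubling give
$\mu_p(B_z)\leq C\delta(z)^{n-np}\omega(B_z)^p$ for all $z\in\Om$. By H\"older's inequality,
\begin{equation}\label{7.1}
\frac1{\omega(B_z)}\int_{B_z\cap\Om}\psi\,w\,dx\leq C\big(\cM(\psi^{p'})(z)\big)^{1/p'},
\quad\psi\geq0.
\end{equation}
The left-hand side is the adjoint of $f\mapsto w\,Tf$, applied to $\psi$. The right-hand side
is bounded on $L^{q'}$, since $q'>p'$. Hence Theorem \ref{t6.1}\,$(iii)$ holds with exponent
$q$.
\end{proof}

\begin{remark}\label{r7.2}
It is instructive to see how the classical threshold at a conical point (cf.\ \cite{Ko67},
\cite{MR10}) arises. Suppose that the NTA domain $\Om$ is smooth away from $0\in\dOm$ and
coincides near $0$ with a cone which is not a half-space. Let $\lambda>0$ be the degree of
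homogeneity of the positive harmonic function vanishing on the boundary of the cone. The
boundary Harnack principle and Hopf's lemma give $g(x)\approx\delta(x)|x|^{\lambda-1}$.
Moreover, $\beta(x)\leq C\delta(x)/|x|$ in $\Om$, while $\beta\geq c$ on $D(0,r)$ for small
$r$, by \eqref{2.1} and \eqref{2.2}. Thus $w(x)\leq C|x|^{\lambda-2}$, with the reverse
inequality on these balls. It follows that \eqref{1.8} holds precisely when $\lambda>2-n/p$.
This condition is open in $p$, so by Corollary \ref{c7.1} it is equivalent to $p$-regularity.
\end{remark}

When harmonic measure scales like surface measure, it disappears from the criterion. This is
the case, for instance, for domains of class $C^{1,\alpha}$ with any $\alpha>0$ (cf.\
\cite{Wi67}).

\begin{corollary}\label{c7.3}
Assume Hypothesis \ref{h2.1}, let $1<p<\infty$, and suppose that
$\omega(B(\xi,r))\approx r^{n-1}$ for $\xi\in\dOm$ and $0<r\leq d_\Om$. Then $\Om$ is
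$p$-regular if and only if there is a constant $C$ such that
\begin{equation}\label{7.2}
\int_\Om\bigg(\frac{\beta(x)}{\delta(x)}\bigg)^p|v(x)|^p\,dx\leq
C\|v\|^p_{W^{1,p}(\bbR^n)},\quad v\in C_0^\infty(\bbR^n).
\end{equation}
\end{corollary}

\begin{proof}
In the present situation $w\approx\beta/\delta$. Put $(If)(x):=\int|x-y|^{1-n}f(y)\,dy$. For
$f\geq0$ supported in $B(x_0,2d_\Om)$, \eqref{5.7} and \eqref{5.8} give
\begin{equation}\label{7.3}
c\,Tf\leq If\leq C(T\cM f+\delta\,\cM f)\quad\text{in }\Om.
\end{equation}
Fix $\vartheta\in C_0^\infty(B(x_0,2d_\Om))$ with $\vartheta=1$ on $\Om$. One has
$|v|\leq CI(|\nabla(\vartheta v)|)$ in $\Om$. Hence Theorem \ref{t6.1}\,$(iii)$ and the second
inequality in \eqref{7.3} imply \eqref{7.2}.

Conversely, \eqref{7.2} extends to all $v\in W^{1,p}(\bbR^n)$ by Fatou's lemma. For
$0\leq f\in L^p(\Om)$, Young's inequality and the boundedness of the Riesz transforms give
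$\|\vartheta If\|_{W^{1,p}(\bbR^n)}\leq C\|f\|_{L^p(\Om)}$. Taking $v=\vartheta If$ and using
the first inequality in \eqref{7.3}, we obtain Theorem \ref{t6.1}\,$(iii)$.
\end{proof}

Trace inequalities such as \eqref{7.2} are the conditions which describe Sobolev multipliers
in \cite{MS09}. In the setting of Corollary \ref{c7.3} the inequality is necessary as well as
sufficient, and its constant need not be small.

Our last result concerns the Neumann problem in the plane. The reduction to the Dirichlet
problem is the familiar one by means of stream functions.

\begin{corollary}\label{c7.4}
Let $\Om\subset\bbR^2$ be a bounded, simply connected Lipschitz domain and let $1<p<\infty$.
Then the conditions of Theorem \ref{t6.1} are also equivalent to the following: for every
$f\in L^p(\Om)$ with $\int_\Om f\,dx=0$, the variational solutions $u\in H^1(\Om)$ of
\begin{equation}\label{7.4}
-\Delta u=f\ \text{ in }\Om,\qquad\partial u/\partial\nu=0\ \text{ on }\dOm,
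\end{equation}
belong to $W^{2,p}(\Om)$.
\end{corollary}

\begin{proof}
Put $\nabla^\perp:=(-\partial_2,\partial_1)$. Every field
$b\in W_0^{1,p}(\Om)^2\subset L^2(\Om)^2$ has an orthogonal decomposition
\begin{equation}\label{7.5}
b=\nabla u+\nabla^\perp v,\quad u\in H^1(\Om),\ v\in H^1_0(\Om)
\end{equation}
(cf.\ \cite[Sect.~I.3]{GR86}). Here $u$ solves \eqref{7.4} with $f=-\dv b$, and
$v=-\cG(\curl b)$. By \eqref{7.5}, $u\in W^{2,p}(\Om)$ if and only if $v\in W^{2,p}(\Om)$.
Bogovski\u\i's theorem (cf.\ \cite[Sect.~III.3]{Ga11}) states that $\dv$ maps
$W_0^{1,p}(\Om)^2$ onto the functions in $L^p(\Om)$ with mean zero. Rotating $b$ by a right
angle shows that the same is true of $\curl$. The stated Neumann regularity is therefore
equivalent to
\begin{equation}\label{7.6}
\cG f\in W^{2,p}(\Om)\quad\text{for all } f\in L^p(\Om)\text{ with }\int_\Om f\,dx=0.
\end{equation}

It remains to deduce \eqref{1.2} from \eqref{7.6}. Choose a bounded $f$ with
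$\int_\Om f\,dx=0$ and $\int_\Om x_1f\,dx=1$, and let $v:=\cG f$. Then
$x_1v\in W^{2,p}(\Om)\cap H_0^1(\Om)$, and $f_1:=-\Delta(x_1v)=x_1f-2\partial_1v$ belongs to
$L^p(\Om)$ and has integral one. Since $\cG f_1=x_1v$, \eqref{1.2} follows by linearity.
\end{proof}

\end{document}
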